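\documentclass[reqno,10pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\bu}{\mathbf u}
\newcommand{\cK}{\mathcal K}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
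\newcommand{\cN}{\mathcal N}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}

\title{The Anderson transition for deformed sparse random matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Anderson transition, sparse random matrices, mobility edge, bulk universality}
\subjclass[2020]{15B52; 60B20; 82B44}

\begin{document}

\begin{abstract}
We study $H=W+\lambda V$, where $W$ is an $N\times N$ diluted Wigner matrix with sparsity parameter $q=N^\phi$, $0<\phi<1/2$, and $V$ is diagonal with independent entries of density $\rho$. We prove that the local eigenvalue statistics at a fixed energy change from GOE to Poisson at an explicit coupling $\lambda_c$ of order $q\log N$. For entries $\pm1/q$ and $q\ge N^{1/4}$, it equals $\frac4\pi\rho(E)\,q\log(N/q^2)$. For every $\phi$ it is smaller than the Bethe lattice prediction by a constant factor. Above $\lambda_c$, typical eigenvectors concentrate on one site. Below $\lambda_c$, they spread over $N^{D+o(1)}$ sites, with an explicit exponent $D$ that vanishes continuously at the transition.
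\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \emph{deformed sparse random matrices}
\begin{align}
H=W+\lambda V,
\end{align}
where $W$ is an $N\times N$ real symmetric sparse random matrix and $V$ is a diagonal matrix whose entries are independent with density $\rho$. A row of $W$ has about $q^2$ nonzero entries, each of order $1/q$. Thus $H$ is an Anderson model on the Erd\H os--R\'enyi graph of mean degree $q^2$. For $q\ge N^\delta$ and $\lambda=O(1)$, under a stability condition at the edges, Lee and Yeo \cite{LY} proved local laws, rigidity and complete delocalization of the eigenvectors. For very large $\lambda$, the eigenvectors are localized and the eigenvalues are essentially independent. The basic question about the model is where one behavior gives way to the other.

When $q\asymp N^{1/2}$, $H$ is the \emph{Rosenzweig--Porter model}, whose local statistics change from GOE to Poisson at $\lambda=N^{1/2+o(1)}$ \cite{LSY,vSW1}. When $q$ is large but fixed, the graph is locally a tree. For entries $\pm1/q$, the theory of Abou-Chacra, Anderson and Thouless \cite{AAT} then places the transition, at the energy $\lambda E$, at
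\begin{align}\label{eq:tree}
\lambda_{\mathrm{tree}}\approx4\rho(E)\,q\log q^2 .
\end{align}
Neither description applies when $q=N^\phi$ with $0<\phi<1/2$. The graph has bounded diameter, so it is far from a tree. On the other hand, the self-energy of a site is dominated by a few of its neighbors, so there is no deterministic self-consistent equation for it.

We locate the transition for every $\phi\in(0,1/2)$. Our main result (Theorem \ref{thm:main}) gives an explicit $\lambda_c\asymp q\log N$ such that, for $\lambda$ a fixed multiple of $q\log N$, the local statistics are those of the GOE if $\lambda<\lambda_c$ and are Poisson if $\lambda>\lambda_c$. The constant in $\lambda_c$ is the norm of a simple integral operator. It is strictly smaller than the constant in \eqref{eq:tree}, which is recovered only as $\phi\to0$.

We also determine the size of the eigenvectors (Theorem \ref{thm:vec}). For $\lambda>\lambda_c$, a typical eigenvector has almost all its mass on one site. For $\lambda<\lambda_c$, it is spread over $N^{D+o(1)}$ sites, where $0<D<1$. When $q\ge N^{1/4}$ and the entries are $\pm1/q$, the formulas read
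\begin{align}
\lambda_c=\frac4\pi\,\rho(E)\,q\log\frac N{q^2},\qquad D=(1-2\phi)\Big(1-\frac\lambda{\lambda_c}\Big).
\end{align}

The cumulant expansions used for $\lambda=O(1)$ are not available here, because a single entry of $W$ can change resolvent entries by a power of $N$. We replace them by three arguments. A moment recursion with a concave test function bounds the width of a level from above. A counting argument for chains of resonant sites gives the matching lower bound. Finally, certain short paths in the graph act on the spectrum as very weak edges. We use them to show that the local statistics are stationary under Dyson Brownian motion, which yields universality.

\subsection{Related works}
The local law and bulk universality for sparse matrices with $q\ge N^\delta$ were proved in \cite{EKYY,HLY}, and bulk universality for deformed Wigner matrices in \cite{LSSY}. The non-ergodic delocalized phase of the Rosenzweig--Porter model was predicted in \cite{KKCA} and established in \cite{vSW2,Be}; see \cite{CEH} for recent developments. For Erd\H os--R\'enyi graphs of logarithmic degree, localization is caused by fluctuations of the degrees \cite{ADK}.

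On the infinite regular tree, localization at strong disorder is due to Aizenman and Molchanov \cite{AM}, and delocalization at weak disorder to Klein \cite{Kl}. Aizenman and Warzel \cite{AW} found the mechanism of resonant delocalization, and Section \ref{sec:lower} is a finite-volume counterpart of their idea. Bapst \cite{Ba} proved the asymptotics \eqref{eq:tree} on the tree, and Aggarwal and Lopatto \cite{AL} proved the existence of mobility edges for large degree. Very small level widths in the window $q\ll\lambda\lesssim q\log q$ were predicted for tree models in \cite{AGKL,MF}.

For random regular graphs of fixed degree, Geisinger \cite{Ge} proved Poisson statistics in a regime of strong localization. Liu and Lopatto \cite{LL} transferred the mobility edge of \cite{AL} to a statement on eigenvectors in macroscopic energy windows. GOE statistics were recently proved without disorder \cite{HHW,OA1} and at sufficiently weak disorder \cite{OA2}; see also \cite{BH} for growing degree. These results on local statistics do not reach the transition. We know of no earlier determination of the threshold for polynomially growing degree.

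\subsection{Organization of the paper}
Sect.~\ref{sec:def} contains the model and the main results. In Sect.~\ref{sec:prelim}, we prove basic estimates and outline the proof. The upper and lower bounds on the level width are proved in Sects.~\ref{sec:upper} and \ref{sec:lower}. In Sect.~\ref{sec:poisson}, we deduce the results on eigenvectors and the Poisson statistics. In Sect.~\ref{sec:goe}, we prove the GOE statistics.

\subsection{Notations}
The letters $c,C$ denote positive constants independent of $N$, which may change between lines, and $a\asymp b$ means $cb\le a\le Cb$. We write $\eta=\Im z$. An event holds \emph{with high probability} if its complement has probability $O(N^{-p})$ for every $p$. We write $X\prec Y$ if, for every $\epsilon>0$, $|X|\le N^\epsilon Y$ with high probability. All statements are for sufficiently large $N$.

\section{Definition and main results}\label{sec:def}

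\subsection{Definition of the model}
\begin{definition}[Diluted Wigner matrices]
Fix $\phi\in(0,1/2)$ and let $q=N^\phi$. Fix a symmetric random variable $M$ with $\E M^2=1$. The real symmetric matrix $W$ has zero diagonal and entries $W_{ij}=q^{-1}B_{ij}M_{ij}$, $i<j$. Here the $B_{ij}$ are Bernoulli variables of mean $q^2/N$, the $M_{ij}$ are copies of $M$, and all are independent. We call $i$ and $j$ neighbors if $B_{ij}=1$.
\end{definition}

\begin{assumption}\label{assm}
The entries $V_i$ of $V$ are i.i.d., independent of $W$, with a density satisfying $\rho(v)\le C/(1+v^2)$. We fix $E\in\R$ such that $\rho(E)>0$ and $\rho$ is Lipschitz near $E$. The coupling is $\lambda=\lambda_0\,q\log N$ for a fixed $\lambda_0>0$.
\end{assumption}

Gaussian, Cauchy and uniform potentials are included. We denote by $\mu_a$ and $\bu_a$ the eigenvalues and normalized eigenvectors of $\lambda^{-1}H$. The eigenvalues are almost surely simple.

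\subsection{The critical coupling}
Set $\alpha=2\phi$. For $\theta>0$, let $\cK_\theta$ be the self-adjoint operator on $L^2(0,\theta/2)$ given by
\begin{align}\label{eq:K}
(\cK_\theta h)(u)=\int_0^{\theta/2}\one\big(|u-v|\le\alpha\le u+v\big)\,h(v)\,\dd v,\qquad \kappa(\theta):=\|\cK_\theta\|.
\end{align}

\begin{lemma}\label{lem:kappa}
The function $\kappa$ is continuous, vanishes on $(0,\alpha]$, and increases strictly from $0$ to $2\alpha$ on $[\alpha,\infty)$. For $\alpha\le\theta\le2\alpha$, we have $\kappa(\theta)=\frac2\pi(\theta-\alpha)$.
\end{lemma}
\begin{proof}
The kernel is continuous in $\theta$ in Hilbert--Schmidt norm and vanishes almost everywhere exactly when $\theta\le\alpha$. The Schur test gives $\kappa\le2\alpha$, and constant test functions give $\kappa(\theta)\to2\alpha$.

Let $\theta>\alpha$ and let $h\ge0$ be a top eigenfunction; it is continuous. If $h(v)>0$, then $h>0$ on $(|v-\alpha|,v+\alpha)\cap(0,\theta/2]$. Iterating gives $h(\theta/2)>0$. So $h$, extended by zero, is not an eigenfunction of $\cK_{\theta'}$ for $\theta'>\theta$, and $\kappa(\theta')>\kappa(\theta)$.

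For $\theta\le2\alpha$, a translation turns the kernel into $\one(x+y\ge L)$ on $[0,L]^2$, with $L=\theta-\alpha$. It has the positive eigenfunction $\sin(\pi x/2L)$, with eigenvalue $2L/\pi$.
\end{proof}

We define
\begin{align}\label{eq:lc}
\lambda_c:=2\kappa(1)\,\rho(E)\,\E|M|\,q\log N,\qquad \beta:=\frac{2\rho(E)\,\E|M|}{\lambda_0},
\end{align}
so that $\lambda_c/\lambda=\beta\kappa(1)$ does not depend on $N$. If $\lambda<\lambda_c$, we define $\theta_*\in(\alpha,1)$ and $D$ by
\begin{align}
\beta\kappa(\theta_*)=1,\qquad D:=1-\theta_*.
\end{align}

\subsection{Main results: Local laws}
Let $G(z)=(\lambda^{-1}H-z)^{-1}$, $m=N^{-1}\Tr G$ and $m_\rho(z)=\int\rho(v)(v-z)^{-1}\dd v$. The \emph{level width} of the site $i$ is $S_i(z):=\Im(-1/G_{ii}(z))$.

\begin{theorem}[Local laws]\label{thm:local}
For every $\epsilon>0$ there is $c>0$ such that the following hold.
\begin{enumerate}
\item With high probability, $|m(z)-m_\rho(z)|\le N^{-c}$ whenever $|\Re z-E|\le c$ and $N^{-1+\epsilon}\le\eta\le10$.
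\item If $\lambda<\lambda_c$, then for each $i$, with probability at least $1-N^{-c}$,
\[
N^{-\theta_*-\epsilon}\le S_i(E+\ii\eta)\le N^{-\theta_*+\epsilon}\qquad\text{for all }\eta\in[N^{-1},N^{-\theta_*}].
\]
\end{enumerate}
\end{theorem}

The averaged law does not see the transition, which occurs when the level width $N^{-\theta_*}$ reaches the level spacing $N^{-1}$.

\subsection{Main results: Eigenvalue and eigenvector behaviors}
Let $\mathrm{Sine}_1$ denote the bulk limit of the GOE eigenvalue process, with unit intensity.

\begin{theorem}[Anderson transition]\label{thm:main}
As $N\to\infty$, the point process $\sum_a\delta_{N\rho(E)(\mu_a-E)}$ converges in distribution, and its correlation functions converge vaguely,
\begin{enumerate}
\item to the Poisson process of unit intensity if $\lambda>\lambda_c$;
\item to $\mathrm{Sine}_1$ if $\lambda<\lambda_c$.
\end{enumerate}
\end{theorem}

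\begin{theorem}[Size of the eigenvectors]\label{thm:vec}
Let $I=I_N$ be intervals whose endpoints tend to $E$. Then $\E\#\{a:\mu_a\in I\}=(\rho(E)+o(1))N|I|$, and the following hold.
\begin{enumerate}
\item If $\lambda>\lambda_c$, then
\[
\E\sum_{\mu_a\in I}\big(1-\|\bu_a\|_\infty^2\big)\le\frac C{\log N}\,N|I|.
\]
\item If $\lambda<\lambda_c$, then for every $\epsilon>0$ there is $c>0$ such that
\[
\E\sum_{\mu_a\in I}\sum_i\bu_a(i)^2\,\one\big(\bu_a(i)^2\notin[N^{-D-\epsilon},N^{-D+\epsilon}]\big)\le N^{-c}\,N|I|.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
For fixed $\lambda_0$, the theorems describe mobility edges at the energies where $\rho$ crosses the level $\lambda_0/(2\kappa(1)\E|M|)$. For $|M|=1$, the ratio of $\lambda_c$ to \eqref{eq:tree} is $\kappa(1)/2\alpha<1$. It equals $1/\pi$ at $q=N^{1/4}$, and by scaling it tends to $1$ as $\phi\to0$. We do not treat the critical case $\lambda=\lambda_c$, couplings $\lambda\ll q\log N$, or non-symmetric $M$.
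\end{remark}

\section{Preliminaries}\label{sec:prelim}

\subsection{Resolvent, minors, and self-energies}
Put $d=q^2=N^\alpha$ and $t=1/(\lambda q)$, so that $dt\log N=1/\lambda_0$. Sect.~\ref{sec:goe} requires our estimates in the presence of a small Gaussian component. We therefore work with
\begin{align}
A=\lambda^{-1}H+\sqrt T\,\Xi,\qquad 0\le T\le t,
\end{align}
where $\Xi$ is an independent GOE matrix with $\E\Xi_{ij}^2=(1+\delta_{ij})/N$. The off-diagonal entries $tB_{ij}M_{ij}+\sqrt T\Xi_{ij}$ are symmetric with variance at most $2t/N$. We absorb the diagonal of $\sqrt T\Xi$ into $V$. The new density satisfies Assumption \ref{assm} uniformly, and $\rho$ and $m_\rho$ change by $O(N^{-1/4})$ near $E$, so we keep the notation.

We allow the size $n$ of $A$ to differ from $N$, keeping the law of each entry and the normalization $m=N^{-1}\Tr G$. Unless stated otherwise, $n=N+O(\log^2N)$, $\Re z=E+o(1)$ and $\eta\ge N^{-2}$, and the estimates are uniform in these parameters and in $T$.

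From now on $G=(A-z)^{-1}$ and $Y_i=\Im G_{ii}$. For a set $\T$ of sites, let $G^{(\T)}$ be the resolvent of the minor with $\T$ removed, extended by zero. For $i\in\T$, let $b_i$ be the part of the $i$-th row of $A$ outside $\T$. The Schur complement formula reads
\begin{align}\label{eq:schur}
(G|_\T)^{-1}=A|_\T-Z,\qquad Z_{ij}=z\delta_{ij}+b_i^\top G^{(\T)}b_j .
\end{align}
For $\T=\{i\}$ we write $G_{ii}=1/(V_i-Z_i)$, so that $S_i=\Im Z_i\ge\eta$. Since $Z_i$ does not depend on $V_i$,
\begin{align}\label{eq:avg}
\E_{V_i}Y_i\le C,\qquad \E_{V_i}|G_{ii}|\le C\log N.
\end{align}
We also use the Ward identity and a trace norm bound, which holds because $G-G^{(\T)}$ has rank $|\T|$:
\begin{align}\label{eq:ward}
\sum_j|G_{ij}|^2=Y_i/\eta,\qquad \|G-G^{(\T)}\|_1\le2|\T|/\eta.
\end{align}
By the spectral theorem,
\begin{align}\label{eq:herglotz}
|\partial_zG_{ij}|\le\sqrt{Y_iY_j}/\eta,\qquad |\partial_zZ_{ij}|\le\sqrt{\Im Z_{ii}\Im Z_{jj}}/\eta.
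\end{align}
Moreover, $\Im G$ and $\Im Z$ change as quadratic forms by at most a factor $r$ when $\eta$ changes by a factor $r\ge1$, and by a bounded factor when $z$ moves a bounded hyperbolic distance. We refer to this as Harnack's inequality.

A \emph{row} is a vector $b$, independent of $A$, whose coordinates are i.i.d. copies of an off-diagonal entry. Its sparse part has coordinates $\mathsf b_u=tB_uM_u$. We write $\P_b,\E_b$ for integration over $b$, and
\[
Z(b)=z+b^\top Gb,\qquad \|b\|_G^2=b^\top(\Im G)b,\qquad S(b)=\Im Z(b)=\eta+\|b\|_G^2 .
\]

\subsection{Wegner bound and averaged local law}
The next lemma is in the spirit of the eigenvalue counting bounds of \cite{CGK}.

\begin{lemma}\label{lem:wegner}
Let $\cN$ be a set of sites. Suppose that, given the other entries, the variables $(V_i)_{i\in\cN}$ are independent with densities bounded by $C$. Then $\|\sum_{i\in\cN}Y_i\|_{L^p}\le C_p(|\cN|+1/\eta)$ for every $p$.
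\end{lemma}
\begin{proof}
Let $J$ be the sum, and $J^{(i)}$ the same sum for $G^{(i)}$. By \eqref{eq:avg} and \eqref{eq:ward},
\[
\E J^p\le\sum_{i\in\cN}\E\,Y_i(J^{(i)}+2/\eta)^{p-1}\le C|\cN|\,\E(J+4/\eta)^{p-1}.
\]
H\"older's inequality concludes the proof.
\end{proof}

Integrating \eqref{eq:herglotz} in $\eta$, we obtain for all $n\le2N$ the first of the bounds
\begin{align}\label{eq:row}
\frac1N\sum_i|G_{ii}|\prec1+\frac1{N\eta},\qquad \E_b|b^\top Gb|\prec t\Big(1+\frac1{N\eta}\Big).
\end{align}
The second follows from the first, since the off-diagonal part of $b^\top Gb$ has variance at most $Ct^2\Im m/(N\eta)$. These bounds hold for any $\Re z$.

The following is an instance of Stein's method for concentration \cite{Ch}.

\begin{lemma}\label{lem:stein}
Let $n=N$ and $\eta\ge1/N$, with $\Re z$ arbitrary. Let $\mathsf f:\C\to\R$ be $C$-Lipschitz with $\mathsf f(0)=0$, and let $a=O(1)$. Suppose that $|\int\mathsf f(\frac1{v-\zeta})\rho(v)\dd v-a|\le\delta$ whenever $|\zeta-z|\le\sqrt t$ and $\Im\zeta\ge\eta$. Then
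\[
\Big|\frac1N\sum_i\mathsf f(G_{ii})-a\Big|\prec\delta+\sqrt t+(N\eta)^{-1/2}.
\]
\end{lemma}
\begin{proof}
Let $J=N^{-1}\sum_i\mathsf f(G_{ii})-a$, and define $J'$ in the same way from $G^{(1)}$. Then $|J-J'|\le C/(N\eta)$ by \eqref{eq:ward}. Given $G^{(1)}$, the variable $\mathsf f(G_{11})-a$ has absolute mean $O(\log N)$. Its mean is $\prec\delta+\sqrt t$, by \eqref{eq:avg}, \eqref{eq:row} and Markov's inequality. By exchangeability, for every $\epsilon>0$,
\[
\E J^{2p}=\E(\mathsf f(G_{11})-a)J^{2p-1}\le N^\epsilon(\delta+\sqrt t)\,\E|J'|^{2p-1}+\frac{N^\epsilon}{N\eta}\E\Big(|J'|+\frac1{N\eta}\Big)^{2p-2}+N^{-2p}.
\]
Young's and Markov's inequalities give the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}(1)]
The function $m_\rho$ is H\"older continuous up to the real axis near $E$. Apply Lemma \ref{lem:stein} to $\mathsf f=\Re$ and $\mathsf f=\Im$, and take a union bound over a net in $z$.
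\end{proof}

\subsection{Outline of proof}
Heuristically, $Z_i\approx z+\sum_jt^2M_{ij}^2G^{(i)}_{jj}$, where $j$ runs over the neighbors of $i$. A neighbor with $S_j=N^{-2u}$ and $|V_j-Z_j|=r$ contributes $N^{-2v}$ to $S_i$, where $N^{-v}=t|M_{ij}|N^{-u}/r$. As $r$ has density about $2\rho(E)$, the $d$ neighbors produce the level $v$ with intensity $\beta N^{v-u}\dd v$.

There are three restrictions on $r$. We have $r\ge S_j$, and essentially $r\le1$. We also need $r\ge t^2$, since otherwise $j$ pushes $Z_i$ out of the range of the potential. Together they give $|u-v|\le\alpha\le u+v$. Contributions below the typical width $N^{-\theta}$ do not matter, which gives $v\le\theta/2$. So the width increases if $\beta\kappa(\theta)>1$ and decreases if $\beta\kappa(\theta)<1$. Sects.~\ref{sec:upper} and \ref{sec:lower} make this rigorous.

For universality, consider a short path whose inner sites are off resonance. It couples its endpoints like an edge of very small weight $\tau$, and we can tune $\tau$ to be just below the level width. If $\theta_*<1$, polynomially many such paths join two resonant sites, and their number obeys a law of large numbers. Conditioning on one of them therefore has no effect on the local statistics. Expanded to second order in $\tau$, this says that the generator of Dyson Brownian motion nearly annihilates local observables in expectation.

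\section{Upper bound on the level width}\label{sec:upper}

\begin{proposition}\label{prop:upper}
Let $0<\theta\le1+\phi$ satisfy $\beta\kappa(\theta)<1$, and put $\sigma=N^{-\theta}$. If $N^{-1-\phi}\le\eta\le\sigma$ and $T\le\sigma$, then
\begin{align}\label{eq:upper}
\E\sqrt{S(b)}\le C\sqrt\sigma.
\end{align}
If moreover $T=0$, then $\E\min\{1,\|b\|_G^2/\sigma\}\le C/\log N$.
\end{proposition}

\subsection{The test function}
Use \eqref{eq:K} to define $\cK_\theta h(u)$ for all $u\in\R$. The series $h_0=\sum_{j\ge0}(\beta\cK_\theta)^j1$ converges to a bounded Lipschitz function on $\R$ with $h_0=1+\beta\cK_\theta h_0$. Mollifying it, we get a function $h\ge1$, bounded with two bounded derivatives, such that
\begin{align}\label{eq:super}
\beta\cK_\theta h\le h-1/2\quad\text{on }\R.
\end{align}
Define $\psi(S)=\sqrt S\,h(u)$, where $S=N^{-2u}$. For large $N$, the function $\psi$ is increasing and concave, hence subadditive, and $s\mapsto\psi(s^2)$ is $C$-Lipschitz.

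We will choose a large constant $C_1$ and then a small $\epsilon>0$. For $\zeta\in\C^+$, put $a=\sqrt{\Im\zeta}$ and
\[
\Phi(\zeta)=\begin{cases}C_1a^2/\sqrt\sigma,&a^2<\sigma,\\
\psi(a^2)\one(|\zeta|\le N^{-\epsilon})+C_1a\,\one(N^{-\epsilon}<|\zeta|\le N^\epsilon)+\epsilon a,&a^2\ge\sigma.\end{cases}
\]
Finally, let $\Psi(Z)=d\,\E\,\Phi\big(t^2M^2/(V_1-Z)\big)$ for deterministic $Z\in\C^+$.

\begin{lemma}\label{lem:Psi}
There are $C_0,c_0>0$, independent of $C_1$, such that for $\epsilon\le\epsilon(C_1)$ and $S=\Im Z\ge N^{-2}$,
\begin{enumerate}
\item $\Psi(Z)\le C_0\sqrt S$;
\item $\Psi(Z)\le(1-c_0)\psi(S)$ if $|Z-z|\le2N^{-\epsilon}$;
\item $\Psi(Z)\le o(1)\sqrt S$ if $|Z-z|\ge N^\epsilon/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $r=|V_1-Z|$, so that $a=t|M|\sqrt S/r$ and $|\zeta|=t^2M^2/r$. Since $\P(r\le x)\le Cx$,
\begin{align}\label{eq:r}
\E[r^{-1};x\le r\le y]\le C(1+\log(y/x)),\qquad \E[r^{-2};r\ge x]\le C/x .
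\end{align}
Recall that $dt\asymp1/\log N$ and $r\ge N^{-2}$. By \eqref{eq:r}, the region $a^2<\sigma$ contributes $O(C_1\sqrt S/\log N)$ to $\Psi$. The region $N^{-\epsilon}<|\zeta|\le N^\epsilon$ contributes $(O(C_1\epsilon)+o(1))\sqrt S$. Also $d\,\E a\le C\sqrt S$. This proves (1). In case (3), the decay of $\rho$ gives $\E r^{-1}=o(1)$, which suffices.

For (2), write $S=N^{-2u}$ and $a=N^{-v}$. It remains to bound $d\,\E[a\,h(v);a^2\ge\sigma,|\zeta|\le1]$. By \eqref{eq:r}, the regions $r\le S\log N$ and $r\ge1/\log N$ contribute $o(\sqrt S)$. Outside them, $r$ has density $2\rho(E)+o(1)$. For fixed $M\ne0$,
\[
v=u+\alpha+\frac{\log r}{\log N}+o(1),\qquad \frac{\dd r}r=\log N\,\dd v.
\]
Up to $o(1)$, the conditions $r\le1$, $r\ge S$ and $|\zeta|\le1$ become $v\le u+\alpha$, $v\ge\alpha-u$ and $v\ge u-\alpha$. The condition $\sigma\le a^2\le1$ becomes $0\le v\le\theta/2$. By dominated convergence in $M$, the term is at most $\sqrt S(\beta\cK_\theta h(u)+o(1))$, uniformly in $Z$. By \eqref{eq:super}, $\Psi(Z)\le\sqrt S(h(u)-1/4)$ for small $\epsilon$.
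\end{proof}

\subsection{Proof of Proposition \ref{prop:upper}}
Let $\mathcal M_n=\E\Psi(Z(b))$ for a matrix of size $n$. We prove a recursion for $1\le n\le N+\sqrt N$. For a neighbor $u$ in the row $b$, put $\zeta_u=\mathsf b_u^2G_{uu}$ and $a_u=\sqrt{\Im\zeta_u}$. By \eqref{eq:schur},
\begin{align}\label{eq:mecke}
\E\sum_u\Phi(\zeta_u)=\frac nN\mathcal M_{n-1}.
\end{align}
Let $\cJ=\{u:a_u^2\ge\sigma\}$ and $\cJ_1=\{u\in\cJ:|\zeta_u|\le N^{-\epsilon}\}$. Write $b=b^0+b^1+b^2$, where $b^1$ and $b^2$ are the restrictions of $\mathsf b$ to $\cJ_1$ and $\cJ\setminus\cJ_1$. These sets do not depend on the signs of the $M_u$. Averaging over the signs and using the concavity of $\psi$, we get
\begin{align}\label{eq:signs}
\E\psi(\|b^1\|_G^2)\le\E\sum_{u\in\cJ_1}\psi(a_u^2),\qquad
\E\|b^0\|_G\le\sqrt\sigma+\frac{\E\|b^0\|_G^2}{\sqrt\sigma}\le C\sqrt\sigma+\E\sum_{u\notin\cJ}\frac{a_u^2}{\sqrt\sigma}.
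\end{align}
Here the Gaussian part contributes $T\,\E\Im m\le C\sigma$ to $\E\|b^0\|_G^2$.

Call $u$ \emph{irregular} if $|b^\top Gb-\zeta_u|>\frac12N^{-\epsilon}(1+|\zeta_u|)$. With $b'=b-\mathsf b_ue_u$, the difference equals $2\mathsf b_u(Gb')_u+b'^\top Gb'$. Condition on $G$ and $\mathsf b_u$. By the Ward identity, the first term has second moment at most $C|\zeta_u|t/(N\eta)$. The second term obeys \eqref{eq:row}. Since $t/(N\eta)\le N^{-\phi}$, the conditional probability that $u$ is irregular is at most $N^{3\epsilon-\phi}$, for $G$ in an event of high probability. Hence
\begin{align}\label{eq:irr}
\E\sum_{u\in\cJ}a_u\one(u\text{ irregular})\le o(1)\,\E\sum_{u\in\cJ}a_u+N^{-2}.
\end{align}

We claim that, with $C_2$ independent of $C_1$,
\begin{align}\label{eq:pointwise}
\Psi(Z(b))&\le(1-c_0)\psi(\|b^1\|_G^2)+C_2(\sqrt\eta+\|b^0\|_G)\notag\\
&\quad+\sum_{u\in\cJ}a_u\Big(C_2\one(N^{-\epsilon}<|\zeta_u|\le N^\epsilon)+C_2\one(u\text{ irregular})+o(1)\Big).
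\end{align}
Suppose first that $|b^\top Gb|\le2N^{-\epsilon}$. Then every $u$ with $|\zeta_u|>N^\epsilon$ is irregular. The claim follows from Lemma \ref{lem:Psi}(2), the Lipschitz property of $\psi$, and
\[
\sqrt{S(b)}\le\|b^1\|_G+\sqrt\eta+\|b^0\|_G+\sum_{u\in\cJ\setminus\cJ_1}a_u.
\]
Otherwise every $u\in\cJ_1$ is irregular, and we also use $\|b^1\|_G\le\sum_{u\in\cJ_1}a_u$. If $|b^\top Gb|<N^\epsilon/2$, every $u$ with $|\zeta_u|>N^\epsilon$ is irregular as well, and we apply Lemma \ref{lem:Psi}(1). In the remaining case we apply Lemma \ref{lem:Psi}(3).

Take $C_1=2C_2$, and assume without loss of generality that $c_0\le1/2$. Then \eqref{eq:mecke}--\eqref{eq:pointwise} give
\[
\mathcal M_n\le C\sqrt\sigma+(1-c_0)\frac nN\mathcal M_{n-1},\qquad \mathcal M_0\le C\sqrt\sigma.
\]
Thus $\mathcal M_n\le C\sqrt\sigma$, and $\E\sqrt{S(b)}\le C\sqrt\sigma+C\epsilon^{-1}\mathcal M_{n-1}\le C\sqrt\sigma$.

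If $T=0$, averaging over the signs and then using \eqref{eq:r} for $V_u$ yields
\[
\E\min\{1,\|b\|_G^2/\sigma\}\le\E\sum_u\min\{1,a_u^2/\sigma\}\le C\,dt\,\E\sqrt{S_1/\sigma}\le C/\log N .
\]
This completes the proof.\qed

\section{Lower bound on the level width}\label{sec:lower}

Throughout this section, $\mathfrak a>0$ is fixed, $N^{-1+\mathfrak a}\le\eta\le t$ and $T\le\eta$. The Gaussian part of each entry then satisfies
\begin{align}\label{eq:gauss}
\sqrt T\,|\Xi_{ij}|\prec N^{-\mathfrak a/2}\eta.
\end{align}

\begin{proposition}\label{prop:lower}
Let $\lambda<\lambda_c$ and $\theta_*<\theta<1$. There is $c>0$ such that $\P(S(b)<N^{-\theta})\le N^{-c}$.
\end{proposition}

\subsection{The self-energy matrix is nearly diagonal}

\begin{lemma}\label{lem:diag}
There is $c=c(\mathfrak a)>0$ such that two independent rows satisfy
\[
\P\big(|b^\top Gb'|>N^{-c}\sqrt{S(b)S(b')}\big)\le N^{-c}.
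\]
\end{lemma}
\begin{proof}
Add two sites $1,2$ with these rows. Put $s_i=\Im Z_{ii}$ and $y=Z_{12}-A_{12}$. By \eqref{eq:schur}, the enlarged resolvent has the entry
\[
G_{12}=\frac y{(V_1-Z_{11})(V_2-Z_{22})-y^2}.
\]
By \eqref{eq:row} and the Ward identity, $|Z_{11}-E|+|Z_{22}-E|+|y|=o(1)$ outside an event of probability $N^{-c}$. Choose $L_i\in[s_i,\max\{s_1,s_2,|y|\}]$ with $L_1L_2=\max\{s_1s_2,|y|^2\}$. Integrating over $|V_i-\Re Z_{ii}|\le L_i$, where $\rho\ge c$, gives
\[
\E_{V_1,V_2}|G_{12}|^2\ge c\min\{1,|y|^2/(s_1s_2)\}.
\]
On the other hand, $\E|G_{12}|^2\le C/(N\eta)$ by exchangeability, \eqref{eq:avg} and \eqref{eq:ward}. Markov's inequality bounds $y$. Finally, $A_{12}$ is negligible by \eqref{eq:gauss} unless $B_{12}=1$, which has probability $d/N$.
\end{proof}

\begin{lemma}\label{lem:pert}
Let $Q$ be real symmetric, let $Z^0$ be diagonal with $\mathsf S=\Im Z^0>0$, and suppose $\|\mathsf S^{-1/2}\mathcal E\mathsf S^{-1/2}\|\le\varsigma\le1/4$. Then $\mathcal G^0=(Q-Z^0)^{-1}$ and $\mathcal G=(Q-Z^0-\mathcal E)^{-1}$ satisfy
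\[
|\mathcal G_{ii}-\mathcal G^0_{ii}|\le2\varsigma\Im\mathcal G^0_{ii},\qquad\|\mathsf S^{1/2}\mathcal G\mathsf S^{1/2}\|\le2.
\]
\end{lemma}
\begin{proof}
We have $\|\mathsf S^{1/2}\mathcal G^0\mathsf S^{1/2}\|\le1$ and $\|\mathsf S^{1/2}\mathcal G^0e_i\|^2=\Im\mathcal G^0_{ii}$. Expand $\mathcal G$ in a Neumann series.
\end{proof}

Lemma \ref{lem:pert} is uniform in $Q$. We may therefore condition the potential on very rare events.

\subsection{Chains of resonances}
Fix $\theta_*<\theta_1<\theta_2<\theta$ and put $\sigma_2=N^{-\theta_2}$.

\begin{lemma}\label{lem:chain}
There are $\epsilon,c>0$ such that $\P_b(S(b)>\sigma_2)>\epsilon$ with probability at least $1-N^{-c}$.
\end{lemma}
\begin{proof}
Let $\cK'$ be the operator on $L^2(0,\theta_1/2)$ with kernel $\one(|u-v|\le\alpha-2\epsilon,\ u+v\ge\alpha+2\epsilon)$. Since $\beta\kappa(\theta_1)>1$, we can fix $\epsilon<\alpha/8$ with
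\begin{align}\label{eq:growth}
(1-4\epsilon)\beta\|\cK'\|>1.
\end{align}
Let $h\ge0$ be a top eigenfunction of $\cK'$; it is continuous. As $\langle h,\cK'h\rangle>0$, there is $u_*\in(\alpha/2+\epsilon,\theta_1/2)$ with $h(u_*)>0$.

Let $\varsigma=N^{-c}$ be the bound in Lemma \ref{lem:diag}, and call a pair of rows \emph{bad} if the event in that lemma occurs. Let $\mathcal A$ be the event that
\[
\P_b(S(b)>\sigma_2)\le\epsilon,\qquad \P_b(|b^\top Gb|>\sqrt t)\le\epsilon,\qquad \P_{b,b'}(\text{bad})\le\sqrt\varsigma.
\]
The last two conditions hold with probability $1-O(\sqrt\varsigma)$, so it suffices to show $\P(\mathcal A)\le N^{-1}$. We fix a matrix $A\in\mathcal A$ of size $n$ and add $k=\lceil\log^2N\rceil$ new sites, labeled $1,\dots,k$. We will show that the new sites form a chain of dominant neighbors with a larger probability than exchangeability permits.

\emph{Step 1: the rows.} Call $b$ \emph{low} if
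\[
S(b)\le\sigma_2,\qquad|b^\top Gb|\le\sqrt t,\qquad\max_u\mathsf b_u^2Y_u\le\sigma_2.
\]
Flip the sign of the coordinate $\mathsf b_u$ attaining the maximum. This preserves the law of $b$, and one of the two rows has $\|\cdot\|_G^2\ge\mathsf b_u^2Y_u$. Hence $\P_b(\text{low})\ge1-4\epsilon$.

Next flip instead the coordinate maximizing $|\mathsf b_u(Gb')_u|$. One of the two rows has $|b^\top Gb'|$ at least this maximum, and both have $S\le9\sigma_2$ if $b$ is low. Hence
\begin{align}\label{eq:single}
\P_{b,b'}\Big(b\text{ is low},\ \max_u|\mathsf b_u(Gb')_u|>3\varsigma\sqrt{\sigma_2S(b')}\Big)\le2\sqrt\varsigma.
\end{align}

Let $b_1,\dots,b_k$ be the rows joining the new sites to the old ones. We require that all are low, and that no pair is bad or satisfies the event in \eqref{eq:single}. We also require that the only edges among new sites are $\{j,j+1\}$, $1\le j<k$, and that the Gaussian parts of the entries among them are at most $N^{-\mathfrak a/3}\eta$. Conditioned on being low, the rows are still independent. A union bound shows that all these requirements hold with probability at least
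\begin{align}\label{eq:rows}
\tfrac12(1-4\epsilon)^k(d/N)^{k-1}.
\end{align}
They do not involve $V_1,\dots,V_k$ or the $M_{j,j+1}$.

\emph{Step 2: the chain.} Put $\zeta_1=0$ and
\[
\Gamma_j=\frac1{V_j-Z(b_j)-\zeta_j},\qquad \zeta_{j+1}=t^2M_{j,j+1}^2\Gamma_j.
\]
Define $u_j,v_j$ by $S(b_j)+\Im\zeta_j=N^{-2u_j}$ and $\Im\zeta_j=N^{-2v_j}$. Given the past, if $|\zeta_j|\le N^{-\epsilon/2}$, then
\begin{align}\label{eq:step}
\P\big(v_{j+1}\in\dd v,\ |\zeta_{j+1}|\le N^{-\epsilon/2}\big)\ge\frac{\beta-o(1)}d\,N^{v-u_j}\,\one\big(|u_j-v|\le\alpha-\epsilon,\ u_j+v\ge\alpha+\epsilon\big)\dd v .
\end{align}
Indeed, $r=1/|\Gamma_j|$ equals $t|M_{j,j+1}|N^{v_{j+1}-u_j}$. Restrict $|M_{j,j+1}|$ to $[1/\log N,\log N]$. For $v$ as in \eqref{eq:step}, the ratios $1/r$, $r/N^{-2u_j}$ and $r/t^2$ are at least $N^{\epsilon-o(1)}$. So $r$ has density $2\rho(E)+o(1)$ there, and a change of variables gives \eqref{eq:step}.

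We have $u_1\in[\theta_2/2,1/2]$. For $j<k_0:=\lceil1/\alpha\rceil+2$, we require $v_{j+1}$ to lie within $1/\log N$ of $\max\{u_*,u_j-\alpha/2\}$. By \eqref{eq:step}, this has probability at least $N^{-C}$, and it gives $v_{k_0}=u_*+o(1)$. For $j\ge k_0$ we require $0\le v_j\le\theta_1/2$. Then $N^{-u_j}=(1+o(1))N^{-v_j}$, because $b_j$ is low. At all steps we also require $|\zeta_j|\le N^{-\epsilon/2}$.

By \eqref{eq:step}, each step after $k_0$ multiplies the expectation of $N^{-v_j}h(v_j)$, restricted to these events, by at least $(\beta\|\cK'\|-o(1))/d$. Since $N^{-v}h(v)\le C$, the requirements of this step hold with probability at least
\begin{align}\label{eq:chainprob}
N^{-C}d^{-k}\big(\beta\|\cK'\|-o(1)\big)^k.
\end{align}

\emph{Step 3: the chain is unique.} Let $G^{[j]}$ be the resolvent on the old sites together with $1,\dots,j$. By Lemma \ref{lem:pert}, $\Im G^{[j]}_{jj}=(1+o(1))\Im\Gamma_j$. So for $j>k_0$,
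\[
t^2M_{j-1,j}^2\Im G^{[j-1]}_{j-1,j-1}\ge N^{-\theta_1}/2.
\]
For an old site $u$ we have $G^{[j-1]}_{uu}=G_{uu}+\sum_{i,i'<j}(Gb_i)_uG^{[j-1]}_{ii'}(Gb_{i'})_u$. By Step 1 and the second bound of Lemma \ref{lem:pert},
\[
\mathsf b_{j,u}^2\Im G^{[j-1]}_{uu}\le\sigma_2+2\sum_{i<j}\frac{|\mathsf b_{j,u}(Gb_i)_u|^2}{S(b_i)}\le2\sigma_2 .
\]

Consider the following walk, started at the site $k$. Delete the current site $x$ and move to the remaining neighbor $u$ that maximizes $M_{xu}^2\Im G_{uu}$, where the resolvent is that of the remaining matrix. Stop if there is no unique maximizer. On the events of Steps 1 and 2, the walk visits $k-1,\dots,k_0$ in order. By exchangeability of the $n+k$ sites, any prescribed itinerary of this length has unconditional probability at most $n^{-(k-k_0)}\le N^{C-k}$. Comparing with \eqref{eq:rows} and \eqref{eq:chainprob}, we get
\[
\P(\mathcal A)\,\big((1-4\epsilon)\beta\|\cK'\|-o(1)\big)^k\le N^C.
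\]
By \eqref{eq:growth}, $\P(\mathcal A)\le e^{-c\log^2N}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:lower}}
Let $0$ be a new site with row $b$, so that $S(b)=S_0$. Fix $0<\epsilon'<\min\{\theta-\theta_2,\alpha\}/3$ and put $\delta=N^{\epsilon'}t$. Let $\cN$ be the set of neighbors $u$ of $0$ with $|V_u-\Re z|\le\delta$ and $|M_{0u}|\ge1/2$. Its size is binomial with mean $\nu=N^{\epsilon'-o(1)}$.

Let $k=\lceil\log^2N\rceil$. The number of ordered $k$-tuples of distinct elements of $\cN$ has mean at most $\nu^k$, and it exceeds $\nu^k/2$ with high probability. Summing over these tuples,
\[
\P(S_0<N^{-\theta})\le N^{-1}+2\,\P\big(S_0<N^{-\theta}\mid1,\dots,k\in\cN\big).
\]
Apply \eqref{eq:schur} with $\T=\{0,\dots,k\}$. The conditioning affects neither $G^{(\T)}$ nor the rows $b_j$. By Lemma \ref{lem:diag}, \eqref{eq:gauss}, \eqref{eq:row} and Lemma \ref{lem:chain}, the following hold with probability $1-N^{-c}$. The only edges in $\T$ are $\{0,j\}$. Lemma \ref{lem:pert} applies, with $\varsigma=o(1)$, to the off-diagonal part of $Z$ and the Gaussian entries. For some $j\ge1$, we have $\Im Z_{jj}>\sigma_2$ and $|Z_{jj}-z|\le\delta$. On this event,
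\[
S_0\ge\frac12\,t^2M_{0j}^2\Im\frac1{V_j-Z_{jj}}\ge c\,\frac{t^2\sigma_2}{\delta^2}\ge N^{-\theta}.
\]
This completes the proof.\qed

\section{Eigenvectors and Poisson statistics}\label{sec:poisson}

\subsection{Proof of Theorems \ref{thm:local} and \ref{thm:vec}}
Theorem \ref{thm:local}(2) is the case $T=0$ of the following statement.

\begin{corollary}\label{cor:width}
Let $\lambda<\lambda_c$ and $\sigma=N^{-\theta_*}$. For every $\epsilon>0$ there is $c>0$ such that, for $T\le N^{-1+c}$ and $E'=E+o(1)$, with probability at least $1-N^{-c}$,
\begin{align}\label{eq:width}
N^{-\epsilon}\sigma\le S_i(E'+\ii\eta)\le N^\epsilon\sigma\qquad\text{for all }\eta\in[N^{-1},\sigma].
\end{align}
\end{corollary}
\begin{proof}
We may assume that $\epsilon$ is small. Apply Proposition \ref{prop:upper} with $\theta=\theta_*-\epsilon/3$, and Markov's inequality, at dyadic $\eta$. Apply Proposition \ref{prop:lower} with $\theta=\theta_*+\epsilon/3$ at dyadic $\eta\ge N^{-1+\epsilon/2}$. Harnack's inequality covers the other values of $\eta$.
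\end{proof}

For the rest of this section $T=0$. The function $Z_1$ is real on $\R$ and increases between its poles. The spectral measure of $A$ at the site $1$ has atoms of mass $1/Z_1'(x)$ at the solutions of $Z_1(x)=V_1$. Let $A^x$ be the matrix $A$ with $V_1$ replaced by $Z_1(x)$. A change of variables gives the spectral averaging formula \cite{SW}: for $\Theta\ge0$,
\begin{align}\label{eq:SA}
\E\sum_a\bu_a(1)^2\,\Theta(\mu_a,A)=\int\E\big[\rho(Z_1(x))\,\Theta(x,A^x)\big]\dd x.
\end{align}
In particular, we have the Wegner estimate $\E\#\{a:\mu_a\in I\}\le CN|I|$.

Write $Z_1(z)=z+\sum_ac_a/(\nu_a-z)$, where $c_a\ge0$ and the $\nu_a$ are the eigenvalues of the minor. For $z=x+\ii\eta$ we always have $Z_1'(x)\ge S_1(z)/\eta$. Outside an event of probability $CN\eta$, no $\nu_a$ lies within $\eta$ of $x$, and then
\begin{align}\label{eq:real}
Z_1'(x)-1\le2\big(S_1(z)/\eta-1\big),\qquad |Z_1(x)-Z_1(z)|\le2S_1(z).
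\end{align}
Taking $\eta=N^{-1-\phi}$ and using \eqref{eq:row}, we see that $Z_1(x)\to E$ in probability for $x=E+o(1)$.

\begin{proof}[Proof of Theorem \ref{thm:vec}]
The formula for the expected number of eigenvalues follows from \eqref{eq:SA} and the preceding sentence.

If $\lambda>\lambda_c$, choose $\theta\in(1,1+\phi)$ with $\beta\kappa(\theta)<1$, and take $\eta=N^{-\theta}$. Proposition \ref{prop:upper} and \eqref{eq:real} give
\begin{align}\label{eq:loc}
\E\min\{1,Z_1'(x)-1\}\le C/\log N .
\end{align}
Since $1-\|\bu_a\|_\infty^2\le\sum_i\bu_a(i)^2(1-\bu_a(i)^2)$, part (1) follows from \eqref{eq:SA}.

If $\lambda<\lambda_c$, use Corollary \ref{cor:width} at $\eta=1/N$ to bound $Z_1'(x)$ from below. Use \eqref{eq:upper} and \eqref{eq:real} at $\eta=N^{-1-\epsilon/2}$, with $\epsilon<\phi$, to bound it from above. Thus $Z_1'(x)\in[N^{D-\epsilon},N^{D+\epsilon}]$ with probability $1-N^{-c}$, and part (2) follows from \eqref{eq:SA}.
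\end{proof}

\subsection{Proof of Theorem \ref{thm:main}(1)}
Let $\xi_N=\sum_a\delta_{N(\mu_a-E)}$. For finitely many $c_j>0$ and $\omega_j\in\C^+$, put
\begin{align}\label{eq:g}
g(u)=\sum_jc_j\Im\frac1{u-\omega_j},\qquad\text{so that}\qquad \xi_N(g)=\sum_jc_j\Im m(E+\omega_j/N).
\end{align}
By the Wegner estimate, $\xi_N$ is tight and $\E\,\xi_N(g\one_{|u|>R})\le C/R$. A measure is determined by its Poisson integral. Therefore convergence of $\xi_N$ in distribution is equivalent to convergence of $\E e^{-\xi_N(g)}$ for all such $g$. By Lemma \ref{lem:wegner}, all moments of $\xi_N(g)$ are bounded, so the correlation functions then converge as well.

Let $\lambda>\lambda_c$. Fix $u\in\R$, and put $x=E+u/N$ and $z=E+\omega_j/N$. We have $|\nu-x|\le C|\nu-z|$ for all real $\nu$. Hence $Z_1'(z)$ and $(Z_1(z)-Z_1(x))/(z-x)$ both equal $1+O(Z_1'(x)-1)$. By \eqref{eq:loc}, they tend to $1$ in probability. Now
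\[
m(z)-\frac1N\Tr G^{(1)}(z)=\frac{Z_1'(z)}{N(V_1-Z_1(z))}.
\]
For the matrix $A$, the right side tends to $0$ in probability. For $A^x$, it tends to $1/(u-\omega_j)$. So passing from $A$ to $A^x$ adds $g(u)+o(1)$ to $\xi_N(g)$, in probability.

Let $L_N(s)=\E e^{-s\xi_N(g)}$. By \eqref{eq:SA}, exchangeability and dominated convergence,
\[
-L_N'(s)=\E\,\xi_N(g)e^{-s\xi_N(g)}=\rho(E)\,L_N(s)\int ge^{-sg}\,\dd u+o(1),
\]
uniformly in $s\in[0,1]$. Hence $L_N(1)\to\exp\big(-\rho(E)\int(1-e^{-g})\big)$, which is the Laplace functional of the Poisson process of intensity $\rho(E)$.\qed

\section{GOE statistics}\label{sec:goe}

In this section $\lambda<\lambda_c$ and $\sigma=N^{-\theta_*}$, so that $N\sigma=N^D$. Put $\mathfrak r=\Re m_\rho(E+\ii0)$ and $E_T=E-\mathfrak rT$. With $c_j,\omega_j$ as in \eqref{eq:g}, let
\[
F(A)=\exp\Big(-\sum_jc_j\Im m(z_j)\Big),\qquad z_j=E_T+\omega_j/N.
\]

\begin{proposition}\label{prop:stat}
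There is $c>0$ such that $|\frac{\dd}{\dd T}\E F(A)|\le N^{1-c}$ for $0<T\le N^{-1+c}$.
\end{proposition}

\subsection{Resonant pairs}
Let $\cZ=E_T+N^{-1}\mathcal W$, where $\mathcal W\subset\C^+$ is a fixed closed disc containing $\ii$ and the $\omega_j$ in its interior. Let $\epsilon>0$ be small, to be chosen later, and put
\[
z_0=E_T+\ii\sigma,\qquad \ell=N^{2\epsilon}\sigma,\qquad\tau_0=N^{-2\epsilon}\sigma.
\]
Let $\chi$ be equal to $1$ on $[0,1]$, equal to $0$ on $[2,\infty)$, and linear in between. For $x\neq y$ and $K=(G(z_0)|_{\{x,y\}})^{-1}$, define
\[
f_x=\chi\Big(\frac1{\ell|G_{xx}(z_0)|}\Big),\qquad w_{xy}=\chi\Big(\frac{|K_{xx}|}\ell\Big)\chi\Big(\frac{|K_{yy}|}\ell\Big)\chi\Big(\frac{|K_{xy}|}\ell\Big).
\]
These weights have three properties, which follow from \eqref{eq:schur}, \eqref{eq:ward} and $\|K\|\le4\ell$ on the support of $w_{xy}$.
\begin{enumerate}
\item[(W1)] Given the other entries, $w_{xy}\ne0$ confines each of $V_x,V_y$ to an interval of length $4\ell$.
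\item[(W2)] The weight $w_{xy}$ is a $C\ell$-Lipschitz function of $G(z_0)|_{\{x,y\}}$. It equals $f_xf_y$ if $G_{xy}(z_0)=0$.
\item[(W3)] If $w_{xy}\ne0$ or $f_xf_y\ne0$, then $x$ and $y$ lie in $\cS:=\{i:Y_i(z_0)\ge\sigma/(4\ell)^2\}$.
\end{enumerate}

\subsection{Paths as weak edges}
Let $k=\lceil2/\alpha\rceil$ and define $\delta$ by $t^{k+1}/\delta^k=\tau_0$. With $c_1=(\theta_*-\alpha)/k$, we have $N^{c_1}t\le\delta\le N^{-\alpha/2}$. Let
\[
U_1=E_T+[\delta,2\delta],\qquad U_2=E_T+[3\delta,4\delta],
\]
and fix $L$ with $\P(0<|M|\le L)>0$.

Let $\widehat A$ be our matrix of size $N+k$, and let $A$ be its minor on $\{1,\dots,N\}$. Hats denote quantities computed from $\widehat A$. For $s=1,2$, a \emph{link of type $s$} is a path $\gamma=(x,y_1,\dots,y_k,y)$ of distinct sites such that all its edges $e$ have $|M_e|\le L$ and all $V_{y_j}$ lie in $U_s$. Its strength is
\[
\tau=(-1)^k\prod_{e\in\gamma}tM_e\Big/\prod_j(V_{y_j}-E_T).
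\]
Let $\E_s$ be the expectation conditioned on $\gamma_0=(1,N+1,\dots,N+k,2)$ being a link of type $s$. Under $\E_s$, the matrix $A$ keeps its law. The strength $\tau$ of $\gamma_0$ is symmetric and independent of $A$, and
\begin{align}\label{eq:tau}
|\tau|\le C\tau_0,\qquad\E_1\tau^2-\E_2\tau^2\ge c\tau_0^2.
\end{align}
Put $\widetilde w_{xy}=\widehat w_{xy}\one(V_x,V_y\notin U_1\cup U_2)$ and $\Delta=e_1e_2^\top+e_2e_1^\top$. In this subsection, $c_0>0$ denotes constants that do \emph{not} depend on $\epsilon$, provided that $\epsilon$ is small enough. We assume $T\le N^{-1+c_0}$.

\begin{lemma}\label{lem:link}
Let $|\Theta|\le1$ be a function of the variables that do not involve the sites of $\gamma_0$. Then
\[
\E_s\big[\widetilde w_{12}F(\widehat A)\Theta\big]=\E_s\big[w_{12}F(A+\tau\Delta)\Theta\big]+O(\ell^2N^{-c_0}),
\]
where $w_{12}$ is computed from $A$. The same holds with $F$ replaced by $1$.
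\end{lemma}
\begin{proof}
Use \eqref{eq:schur} with $\T=\gamma_0$. Let $c_2\le D/3$ be admissible in Lemma \ref{lem:diag} for $\mathfrak a=D$, and put $\epsilon_0=\min\{c_1,c_2\}/10$. Let $\Omega$ be the event on which the following hold.
\begin{itemize}
\item There are no further edges in $\gamma_0$, and the Gaussian parts of the entries in $\gamma_0$ are at most $\sigma$.
\item Each $\Im Z_{ii}$ obeys \eqref{eq:width} at $E_T$ with exponent $\epsilon_0$, and $|Z_{ii}(z_0)-z_0|\le N^{\epsilon_0}t$.
\item For $i\ne j$, $|Z_{ij}(z_0)|\le\sigma$.
\item At $E_T+\ii N^{-1+\epsilon_0}$, we have $|Z_{12}|\le\frac12\sqrt{\Im Z_{11}\Im Z_{22}}$.
\end{itemize}
By \eqref{eq:row}, \eqref{eq:gauss}, Lemma \ref{lem:diag} and Corollary \ref{cor:width}, $\Omega^c$ has probability at most $N^{-c_0}$. It does not depend on $V_1,V_2$. By (W1), it contributes $O(\ell^2N^{-c_0})$ to each side.

We now work on $\Omega$. By Harnack's inequality,
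\begin{align}\label{eq:imlow}
\Im Z|_{\{1,2\}}\ge cN^{-2\epsilon_0}\sigma\quad\text{on }\cZ.
\end{align}
Let $K^0$ be the real tridiagonal matrix on $\gamma_0$ with diagonal entries $V_i-\Re Z_{ii}(z_0)$ and off-diagonal entries $tM_e$. Integrating \eqref{eq:herglotz} from $z_0$, we get
\[
\widehat A|_{\gamma_0}-Z(z)=K^0+O(N^{2\epsilon_0}\sigma),\qquad z\in\cZ\cup\{z_0\}.
\]
Note that $N^{2\epsilon_0}\sigma\le t$. The block of $K^0$ on the $k$ inner sites is $\operatorname{diag}(V_i-E_T)+O(N^{\epsilon_0}t)$, so its inverse has norm $O(1/\delta)$. It is coupled to the endpoints by entries of size $O(t)$. Eliminating the inner sites therefore gives
\begin{align}\label{eq:eff}
(\widehat G|_{\{1,2\}})^{-1}=(G|_{\{1,2\}})^{-1}+\begin{pmatrix}r_1&\tau\\ \tau&r_2\end{pmatrix}+O(N^{2\epsilon_0-c_1}\sigma),\qquad z\in\cZ\cup\{z_0\}.
\end{align}
Here $r_1,r_2=O(t)$ are real and depend neither on $z$ nor on $V_1,V_2$. The determinant of the inner block is constant on $\cZ$ up to a factor $1+O(N^{-c_1})$.

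Let $A'$ be the matrix $A$ with $V_i$ replaced by $V_i+r_i$, $i=1,2$. By \eqref{eq:imlow} and \eqref{eq:eff},
\[
\frac{\det(\widehat A-z)}{\det(A'+\tau\Delta-z)}=\text{const}\cdot\big(1+O(N^{4\epsilon_0-c_1})\big),\qquad z\in\cZ.
\]
Since $Nm=-\partial_z\log\det$, Cauchy's estimate gives $F(\widehat A)=F(A'+\tau\Delta)+O(N^{-c_1/2})$.

At $z_0$, all off-diagonal entries in \eqref{eq:eff} are $O(\sigma)$, hence smaller than $\ell$. Thus $\widehat w_{12}=w_{12}(A')+O(N^{-c_1/2})$. Both weights vanish outside a set of $(V_1,V_2)$ of area $O(\ell^2)$. On this set $|V_i-E_T|\le CN^{\epsilon_0}t<\delta$, so $\widetilde w_{12}=\widehat w_{12}$. Finally, the substitution $V_i\mapsto V_i-r_i$ changes the density there by $O(t)$.
\end{proof}

Let $\mathcal P_s$ be the set of links of type $s$ in $\widehat A$, and define
\[
X_s=\frac1{\ell^2\,\E|\mathcal P_s|}\sum_{(x,\dots,y)\in\mathcal P_s}\widetilde w_{xy},\qquad\text{where}\quad\E|\mathcal P_s|\asymp Nd(d\delta)^k=N^{1-o(1)}/\tau_0 .
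\]
For any bounded $\Theta$ that is invariant under relabeling of the sites, exchangeability gives
\begin{align}\label{eq:palm}
\E[X_s\Theta]=\ell^{-2}\,\E_s[\widetilde w_{12}\Theta].
\end{align}

\begin{lemma}\label{lem:lln}
We have $\E|X_1-X_2|\le N^{-c_0}$.
\end{lemma}
\begin{proof}
Let $X_s'$ and $\cS'$ be the analogues of $X_s$ and $\widehat\cS$ after the sites of $\gamma_0$ are removed, with the same normalization. We first show that
\begin{align}\label{eq:stable}
|X_s-X_s'|\prec N^{12\epsilon-D}.
\end{align}

Fix a site $x$. Let $p_j(y)$ count the paths of length $j\le k+1$ from $x$ to $y$ whose inner potentials lie in $U_1\cup U_2$. Each site has $\prec d$ neighbors, of which $\prec d\delta$ have potential in $U_1\cup U_2$. Thus $\sum_yp_j(y)\prec d(d\delta)^k\le1/\tau_0$.

Also $\max_yp_j(y)\prec1$, by induction on $j$. Indeed, in the graph without $y$ there are $\prec(d\delta)^k$ candidates for the last inner site. Each is independently a neighbor of $y$ with probability $d/N$, and $(d\delta)^kd/N\le1$.

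Now condition on the graph and on the set $\{i:V_i\in U_1\cup U_2\}$. Apply Lemma \ref{lem:wegner} to the endpoints $y$ outside this set. By (W3), the number of our paths from $x$ that end at such a site in $\widehat\cS\cup\cS'$ is
\begin{align}\label{eq:paths}
\prec\frac{\ell^2}\sigma\Big(\frac1{\tau_0}+\frac1\sigma\Big)\le2N^{6\epsilon}.
\end{align}
In particular, $\prec N^{12\epsilon}$ links of nonzero weight meet $\gamma_0$.

Consider next the links that avoid $\gamma_0$. By \eqref{eq:ward} and the singular value decomposition, there are $\varrho_x\ge0$ with $\sum_x\varrho_x\le C/\sigma$ such that the block of $\widehat G(z_0)-\widehat G^{(\gamma_0)}(z_0)$ on $\{x,y\}$ has norm at most $\varrho_x+\varrho_y$. By (W2), (W3) and \eqref{eq:paths}, the total change of their weights is $\prec N^{6\epsilon}\ell/\sigma=N^{8\epsilon}$. Since $\ell^2\E|\mathcal P_s|\ge N^D$, this proves \eqref{eq:stable}. The bound also holds under $\E_s$, because the conditioning event has probability at least $N^{-C}$.

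Let $X=X_1-X_2$ and $X'=X_1'-X_2'$. For $a>0$, let $\Theta_a(x)=\max\{-1,\min\{1,x/a\}\}$. By \eqref{eq:palm}, \eqref{eq:stable} and (W1),
\[
\E|X|\le a+\E X\Theta_a(X)=a+\ell^{-2}(\E_1-\E_2)\big[\widetilde w_{12}\Theta_a(X')\big]+O(N^{13\epsilon-D}/a).
\]
Apply Lemma \ref{lem:link} with $F$ replaced by $1$. Its main term is the same for $s=1$ and $s=2$, so the middle term above is $O(N^{-c_0})$. Take $a=N^{-D/4}$ and $\epsilon\le D/26$.
\end{proof}

Combining \eqref{eq:palm} for $\Theta=F(\widehat A)$ with Lemmas \ref{lem:link} and \ref{lem:lln}, we obtain
\begin{align}\label{eq:key}
\big|(\E_1-\E_2)\big[w_{12}F(A+\tau\Delta)\big]\big|\le\ell^2N^{-c_0}.
\end{align}

\subsection{Proof of Proposition \ref{prop:stat}}
We now fix $\epsilon$, small enough for \eqref{eq:key} and at most $\min\{c_0,D\}/30$. The constants $c$ below may depend on $\epsilon$. Let $\partial_{xy}$ be the derivative in the direction $e_xe_y^\top+e_ye_x^\top$. Adding $s$ times this matrix multiplies $\det(A-z)$ by
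\begin{align}\label{eq:det}
(1+sG_{xy})^2-s^2G_{xx}G_{yy}.
\end{align}
Hence
\begin{align}\label{eq:dm}
\partial_{xy}m=-\frac2N\partial_zG_{xy},\qquad\partial_{xy}^2m=\frac2N\partial_z\big(G_{xy}^2+G_{xx}G_{yy}\big).
\end{align}
Let $\partial_E$ be the derivative under a common real shift of the $z_j$. Gaussian integration by parts gives
\begin{align}\label{eq:gen}
\frac{\dd}{\dd T}\E F=\frac1{4N}\sum_{x,y}\E\,\partial_{xy}^2F-\mathfrak r\,\E\,\partial_EF.
\end{align}

Call a site \emph{typical} if it satisfies \eqref{eq:width} at $E_T$. This event has probability $1-N^{-c}$ and does not depend on the potential at that site. Put $z_*=E_T+\ii/N$. By \eqref{eq:herglotz}, Harnack's inequality, subharmonicity and the Ward identity,
\begin{align}\label{eq:sup}
\sup_\cZ|G_{xx}|\le C|G_{xx}(z_*)|,\qquad\sum_y\sup_\cZ|G_{xy}|^2\le CN\,Y_x(z_*).
\end{align}
We split the sum in \eqref{eq:gen} with the weights $f_xf_y$ and $1-f_xf_y$.

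\emph{Step 1: resonant pairs.} Let $\cQ=\sup_\cZ(|G_{12}|^2+|G_{11}G_{22}|)$. If $1$ and $2$ are typical, integrating \eqref{eq:herglotz} from $z_0$ and using $Y_x\le1/S_x$ gives $\cQ\le N^{3\epsilon}\sigma^{-2}$. If $1$ is not typical, we average over the second index and use \eqref{eq:sup}, \eqref{eq:row} and \eqref{eq:avg}. The same averaging bounds $\E\cQ$. Thus
\begin{align}\label{eq:UI}
\E\cQ\le N^{o(1)},\qquad\E[\cQ;\cQ>N^{3\epsilon}\sigma^{-2}]\le N^{-c}.
\end{align}

By \eqref{eq:det} and Cauchy's estimate, the $j$-th derivative of $s\mapsto F(A+s\Delta)$ is $O(\cQ^{j/2})$ for $|s|\le c\cQ^{-1/2}$. Since $0\le F\le1$ and $\tau$ is symmetric,
\[
\Big|\E_s[F(A+\tau\Delta)\mid A]-F-\tfrac12(\E_s\tau^2)\,\partial_{12}^2F\Big|\le C\tau_0^2\cQ\min\{1,\tau_0^2\cQ\}.
\]
By \eqref{eq:UI}, the right side has expectation at most $\tau_0^2N^{-c}$. Now \eqref{eq:tau} and \eqref{eq:key} give
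\[
|\E\,w_{12}\partial_{12}^2F|\le C(\ell/\tau_0)^2N^{-c_0}+N^{-c}\le CN^{-c}.
\]

Next we replace $w_{12}$ by $f_1f_2$. Lemma \ref{lem:wegner} gives $\P(1,2\in\cS)\le C\ell^4/\sigma^2$, and the Ward identity gives $\E|G_{12}(z_0)|^2\le CN^{-D}$. By (W2), (W3) and the Cauchy--Schwarz inequality,
\[
\E|w_{12}-f_1f_2|\le C\ell^3\sigma^{-1}N^{-D/2}.
\]
By \eqref{eq:UI}, $\E|w_{12}-f_1f_2|\cQ\le CN^{9\epsilon-D/2}+N^{-c}$. Hence $|\E f_1f_2\partial_{12}^2F|\le N^{-c}$.

For the diagonal terms, we use $|G_{11}|^2=Y_1/S_1$ and $S_1(z_*)\ge1/N$:
\[
\E|\partial_{11}^2F|\le C\,\E|G_{11}(z_*)|^2\le C\,\E\,S_1(z_*)^{-1}\le CN^\epsilon/\sigma+CN^{1-c}.
\]
Altogether, the terms with weight $f_xf_y$ contribute $O(N^{1-c})$ to \eqref{eq:gen}.

\emph{Step 2: the other pairs.} Let $z$ lie in $\cZ$ or on the segment $[z_*,z_0]$. If $x$ is typical, then $|Z_x(z)-Z_x(z_0)|\le\ell/2$ by \eqref{eq:herglotz}. So $f_x<1$ implies $|V_x-Z_x(z)|\ge\ell/2$, and $\E_{V_x}(1-f_x)Y_x(z)\le CS_x(z)/\ell\le CN^{-\epsilon}$. Using \eqref{eq:avg} for atypical sites, we conclude that
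\begin{align}\label{eq:nonres}
\E(1-f_x)Y_x(z)\le N^{-c}.
\end{align}

Let $m_0(z)=N^{-1}\sum_x(1-f_x)G_{xx}(z)$. We apply Lemma \ref{lem:stein} at $z_0$ to the $C$-Lipschitz function $\mathsf f(y)=(1-\chi(1/\ell|y|))\Re y$. Since $\rho$ is Lipschitz near $E$ and the term containing $\chi$ is odd in $v-\Re\zeta$,
\[
\int\mathsf f\Big(\frac1{v-\zeta}\Big)\rho(v)\,\dd v=\Re m_\rho(\zeta)+O(\ell)=\mathfrak r+O(N^{-c}),\qquad|\zeta-z_0|\le\sqrt t.
\]
So $|\Re m_0(z_0)-\mathfrak r|\prec N^{-c}$. By \eqref{eq:nonres} and \eqref{eq:herglotz}, we have $\E\Im m_0(z_0)\le N^{-c}$ and $\E|m_0'(z)|\le N^{-c}/\eta$. Integrating along the segment and using Harnack's inequality on $\cZ$, we get
\begin{align}\label{eq:m0}
\E\sup_\cZ|m_0-\mathfrak r|\le N^{-c}.
\end{align}

Expand $\partial_{xy}^2F$ by \eqref{eq:dm} and multiply by $1-f_xf_y\le(1-f_x)+(1-f_y)$. All terms containing $G_{xy}$ are $O(\sup_\cZ|G_{xy}|^2)$. By \eqref{eq:sup} and \eqref{eq:nonres}, they contribute $O(N^{1-c})$ to \eqref{eq:gen}. The remaining terms contribute
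\[
-\E\,F\sum_jc_j\Im\tfrac12\partial_z\big(m^2-(m-m_0)^2\big)(z_j).
\]
On $\cZ$ we have $|m|+|m_0|\prec1$ and $m^2-(m-m_0)^2=2mm_0-m_0^2$. By \eqref{eq:m0} and Cauchy's estimate, the last display equals
\[
-\mathfrak r\,\E\,F\sum_jc_j\Im m'(z_j)+O(N^{1-c})=\mathfrak r\,\E\,\partial_EF+O(N^{1-c}).
\]
This cancels the last term of \eqref{eq:gen}.\qed

\subsection{Proof of Theorem \ref{thm:main}(2)}
We use the fixed energy universality of Dyson Brownian motion, due to Landon, Sosoe and Yau, in the following form.

\begin{proposition}[Theorem 2.2, \cite{LSY}]\label{prop:LSY}
Fix $\delta>0$. Let $N^{-1+\delta}\le\eta_*\le N^{-\delta}$ and $N^\delta\eta_*\le r_*\le N^{-\delta}$. Let $A_0$ be deterministic real symmetric matrices with $\|A_0\|\le N^C$, whose normalized resolvent traces satisfy $c\le\Im m(z)\le C$ for $|\Re z-E|\le r_*$ and $\eta_*\le\eta\le10$. Let $N^\delta\eta_*\le T\le N^{-\delta}r_*^2$ and $|E'-E|\le r_*/2$. Denote by $\rho_T$ the density of the free convolution of the spectral distribution of $A_0$ with the semicircle law of variance $T$. Then the correlation functions of the eigenvalues of $A_0+\sqrt T\Xi$, centered at $E'$ and rescaled by $N\rho_T(E')$, converge vaguely to those of $\mathrm{Sine}_1$.
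\end{proposition}

Let $c\le1/4$ be as in Proposition \ref{prop:stat}. Take $T=N^{-1+c/2}$, $\eta_*=N^{-1+c/4}$, $r_*=N^{-1/4}$ and $E'=E_T$. By Theorem \ref{thm:local}(1) and the tail assumptions, $A_0=\lambda^{-1}H$ satisfies the hypotheses with probability $1-o(1)$.

To compute $\rho_T(E_T)$, let $m$ refer to $A_0$, and let $\omega$ be the subordination point of $E_T$. By \cite{Bi}, it satisfies
\[
\pi\rho_T(E_T)=\Im m(\omega),\qquad|\omega-E_T|\le\sqrt T,\qquad\frac TN\sum_a|\mu_a-\omega|^{-2}\le1.
\]
The last inequality gives $T\Im m(\Re\omega+\ii y)\le y$ for all $y>\Im\omega$. By Theorem \ref{thm:local}(1), this forces $\Im\omega\ge cT$. The same theorem then gives $\rho_T(E_T)=\rho(E)+o(1)$.

The process $\mathrm{Sine}_1$ is determined by its correlation functions. Hence $\E F(A)$ at time $T$ converges to the Laplace functional, at the function $g$ of \eqref{eq:g}, of $\mathrm{Sine}_1$ with intensity $\rho(E)$. By Proposition \ref{prop:stat}, its value at time $0$ differs by at most $N^{-c/2}$. That value is $\E e^{-\xi_N(g)}$, and the theorem follows.\qed

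\end{document}
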